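\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Zx}{\mathbb{Z}[x]}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}

\title{Tur\'an's Constant for the Distance to an Irreducible Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tur\'an asked whether every $f(x)\in\Zx$ of degree $n$ lies within a bounded distance of an irreducible polynomial of degree at most $n$, and it has been conjectured that distance $2$ always suffices. We disprove this conjecture in every degree $n\ge454$. We then prove that, for large $n$, distance $4$ suffices for every $f(x)$, monic or not, whose coefficients have absolute values summing to at most $2^{n^{1/3}/\ln n}$. If, in addition, some prime divides the leading coefficient exactly once, then distance $3$ suffices, and this is best possible.
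\end{abstract}
\maketitle

\section{Introduction}

For $f(x)\in\Zx$, let $L(f)$ be the sum of the absolute values of the coefficients of $f(x)$. Irreducibility will always be over $\Q$. A problem of Tur\'an, recorded in \cite{S67}, asks for an absolute constant $C$ such that each $f(x)\in\Zx$ of degree $n\ge1$ satisfies $L(f-g)\le C$ for some irreducible $g(x)\in\Zx$ of degree at most $n$.

Earlier work gives up one of these requirements. Schinzel \cite{S70} obtained $C=3$ by letting $\deg g$ be as large as $\exp\big((5n+7)(\|f\|^2+3)\big)$, where $\|f\|^2$ is the sum of the squares of the coefficients. Banerjee and Filaseta \cite{BF10} made this bound linear in $n$, though it remains exponential in $\|f\|^2$. Computations of Filaseta and Mossinghoff \cite{FM12} give $C=5$ when $n\le40$. Dubickas and Sha \cite{DS18} proposed asking only that $g(x)$ be squarefree. For that problem, Filaseta and Moy \cite{FM20} reached the distance $(\ln n)^{2\ln2+\epsilon}$, which Banerjee and Kundu \cite{BK24} lowered to $O(\ln n)$. For the problem as Tur\'an posed it, we have found no bound independent of $n$ in the literature, even for polynomials with coefficients $0$ and $1$.

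The expected answer, argued for by Filaseta \cite{F14} and stated as \cite[Conjecture~1.1]{FM20}, has been the following.

\begin{conjecture}\label{conj}
Tur\'an's problem has an affirmative answer with $C=2$.
\end{conjecture}

Our first result is that Conjecture~\ref{conj} is false, even for monic polynomials with $L(f)$ bounded.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c_0$ with the following property. For each $n\ge454$ and each integer $a\ne0$, there is an $f(x)\in\Zx$ of degree $n$, with leading coefficient $a$ and $L(f)\le c_0|a|$, such that every $g(x)\in\Zx$ with $\deg g\le n$ and $L(f-g)\le2$ is reducible.
\end{theorem}

Lower bounds are known for the analogous problem over finite fields \cite{BF10,F14}. They do not carry over to $\Zx$, since an irreducible polynomial may factor modulo a prime.

Our main result shows that the conjecture fails only narrowly, at least when the coefficients are not extremely large in terms of the degree.

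\begin{definition}
For $n\ge2$ and $f(x)\in\Zx$, let $\delta_n(f)$ be the least value of $L(f-g)$ over the irreducible $g(x)\in\Zx$ of degree at most $n$. Also, put
\[
\lambda=\lambda(n)=n^{1/3}/\ln n.
\]
\end{definition}

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that the following hold for all $n\ge n_0$ and all $f(x)=\sum_{j=0}^na_jx^j\in\Zx$.
\begin{enumerate}
\item[(i)] If $L(f)\le2^{\lambda}$, then $\delta_n(f)\le4$.
\item[(ii)] If a prime $p$ divides $a_n$ exactly once or $a_0$ exactly once, and $L(f)\le p^{\lambda}$, then $\delta_n(f)\le3$.
\item[(iii)] If the hypotheses of {\rm(ii)} hold and neither $x$ nor $x^2-1$ divides $f(x)$, then $\delta_n(f)\le2$.
\end{enumerate}
In each case, an irreducible polynomial within the stated distance can be found without changing $a_n$.
\end{theorem}

We allow $a_n=0$. The prime $p$ is unrestricted, so in each large degree, parts (ii) and (iii) apply to polynomials with arbitrarily large coefficients. In the range of part (i), the two theorems determine Tur\'an's constant to within $1$ for every leading coefficient, and exactly for almost every leading coefficient.

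\begin{corollary}\label{cor:exact}
Fix an integer $a\ne0$. Let $C(n,a)$ be the maximum of $\delta_n(f)$ over the $f(x)\in\Zx$ of degree $n$ with leading coefficient $a$ and $L(f)\le2^{\lambda}$. For all sufficiently large $n$, we have $C(n,a)\in\{3,4\}$, and $C(n,a)=3$ if some prime divides $a$ exactly once.
\end{corollary}

We also obtain a statement about all polynomials. At the cost of replacing $3$ by $4$, the exponential dependence on the coefficients in \cite{BF10,S70} becomes polylogarithmic.

\begin{corollary}\label{cor:all}
For each $\epsilon>0$, there is a constant $c_\epsilon$ such that every non-zero $f(x)\in\Zx$ satisfies $L(f-g)\le4$ for some irreducible $g(x)\in\Zx$ with
\[
\deg g\le\max\big\{\deg f,\ c_\epsilon\big(\ln(2L(f))\big)^{3+\epsilon}\big\}.
\]
\end{corollary}

We do not settle Tur\'an's problem for coefficients of unrestricted size, and we do not know whether the $4$ in part (i) is ever needed. Our results suggest a replacement for Conjecture~\ref{conj}.

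\begin{question}
Is $\delta_n(f)\le3$ for every $f(x)\in\Zx$ of degree $n\ge2$?
\end{question}

The idea behind Theorem~\ref{thm:main} is as follows. Suppose $p$ divides the leading coefficient of $G(x)$ exactly once, and consider the polynomials $G(x)\pm(x^i+x^j)$ with $i$ and $j$ small. Each reducible one has a factor whose roots are integral at $p$. We place such roots, taken from many members of the family at once, in a single determinant. The determinant is non-zero and is divisible by a very high power of $p$. It is also small, because $G(\alpha)$ is small at each of these roots $\alpha$. This bounds the number of roots, apart from roots of unity, which we handle by a sieve.

The use of such determinants goes back to Cantor and Straus \cite{CS82} and to Bombieri and Pila \cite{BP89}. The need to treat cyclotomic factors separately is familiar from \cite{S70}. Unlike the method of Breuillard and Varj\'u \cite{BV19} for random polynomials, the argument uses nothing about the zeta functions of the fields generated by the roots.

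\section{Proofs of Theorem~\ref{thm:lower} and Corollaries~\ref{cor:exact} and~\ref{cor:all}}

The factor $x^K-1$ below plays the part of the number $2^{2^k}-1$ in Crocker's work \cite{C71} on integers that are not a prime plus two powers of $2$. The remaining cases are handled by the Chinese Remainder Theorem with cyclotomic moduli, as in the construction for $k$-free polynomials in \cite{FM20}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $K$ be the largest power of $2$ not exceeding $n-198$. Then $K\ge256$, so
\[
K+198\le n<3K.
\]
Let $w_1(x),\dots,w_8(x)$ be the polynomials
\[
\pm1,\qquad\pm2,\qquad\pm(1+x^K),\qquad\pm(1+x^{2K}),
\]
and let $m_1,\dots,m_8$ be $15,21,33,35,39,51,55,57$. Write $\Phi_m(x)$ for the $m$th cyclotomic polynomial. Each $m_r$ is a product of two distinct odd primes, so the roots of $\Phi_{m_r}(x)$ sum to $1$. Hence
\[
\Pi(x):=\prod_{r=1}^8\Phi_{m_r}(x)=x^{196}-8x^{195}+\cdots.
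\]

For $m>m'\ge1$, the resultant of $\Phi_m(x)$ and $\Phi_{m'}(x)$ is $\pm1$ unless $m/m'$ is a prime power (see \cite{A70}). Two monic polynomials with resultant $\pm1$ generate the unit ideal of $\Zx$. Thus the $\Phi_{m_r}(x)$ are pairwise comaximal, and $x(x^K-1)$ is invertible modulo each of them. It follows that there is a unique $q(x)\in\Zx$ of degree less than $196$ with
\[
x(x^K-1)q(x)\equiv-w_r(x)\pmod{\Phi_{m_r}(x)}\qquad\text{for }1\le r\le8.
\]
These congruences depend only on $K$ modulo $m_1\cdots m_8$, so $L(q)$ is bounded by an absolute constant. Set
\[
f(x)=x(x^K-1)\big(ax^{n-K-197}\,\Pi(x)+q(x)\big)=ax^n-8ax^{n-1}+\cdots.
\]
Then $L(f)\le c_0|a|$ for an absolute constant $c_0$.

Let $g(x)=f(x)+u(x)$, where $\deg u\le n$ and $L(u)\le2$. The coefficient of $x^{n-1}$ in $g(x)$ is not zero, so $\deg g>K$. It therefore suffices to find a non-constant factor of $g(x)$ of degree less than $K$.

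If $u(0)=0$, then $x$ is such a factor. If $u(x)=w_r(x)$, then $\Phi_{m_r}(x)$ is one. If $u(x)=\pm(1-x^j)$, then $x-1$ is one. Since $n<3K$, the only other possibility is $u(x)=\pm(1+x^j)$ with $K\nmid j$. In that case, let $2^b$ be the largest power of $2$ dividing $j$. Then $2^b<K$, and $x^{2^b}+1$ divides both $1+x^j$ and $x^K-1$. Hence it divides $g(x)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact} assuming Theorem~\ref{thm:main}]
For large $n$, we have $c_0|a|\le2^\lambda$, so Theorem~\ref{thm:lower} gives $C(n,a)\ge3$. The upper bounds follow from parts (i) and (ii) of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all} assuming Theorem~\ref{thm:main}]
Choose an integer $n_1\ge n_0$, depending only on $\epsilon$, such that $\lambda(n)\ge n^{1/(3+\epsilon)}$ for all $n\ge n_1$. Now apply part (i) with
\[
n=\max\big\{\deg f,\ n_1,\ \lceil(\log_2L(f))^{3+\epsilon}\rceil\big\}.\qedhere
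\]
\end{proof}

\section{Preliminaries to Theorem~\ref{thm:main}}

From here on, $n$ exceeds a sufficiently large absolute constant. All implied constants are absolute, and all terms $o(\cdot)$ are uniform in every parameter other than $n$. Let $G(x)\in\Zx$ have degree exactly $n$, and put
\[
k=\big\lfloor n^{2/3}(\ln n)^{1/2}\big\rfloor,\qquad\ell=\ln\big(nL(G)\big).
\]
The perturbations we use are the elements of
\[
\cU=\big\{\eta(x^i+x^j):\ \eta=\pm1,\ 1\le i<j\le k\big\}.
\]
Let $\cR$ be the set of complex numbers, other than $0$ and roots of unity, that are roots of $G(x)+u(x)$ for some $u(x)\in\cU$.

For a place $v$ of a number field $\K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\Q$, and put $\omega_v=[\K_v:\Q_v]/[\K:\Q]$. The weights $\omega_v$ above any one place of $\Q$ sum to $1$. The product formula states that $\sum_v\omega_v\ln|\beta|_v=0$ for non-zero $\beta\in\K$. The height
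\[
h(\alpha)=\sum_v\omega_v\ln\max\{1,|\alpha|_v\}
\]
does not depend on the field $\K$ containing $\alpha$ (see \cite[Chapter~1]{BG06}). We call $\alpha$ \emph{$p$-integral} if $|\alpha|_v\le1$ for all $v$ above the prime $p$. The roots of an integer polynomial with leading coefficient prime to $p$ are $p$-integral.

We first note that one element of $\cR$ cannot serve many perturbations.

\begin{lemma}\label{lem:mult}
Each $\alpha\in\cR$ is a root of $G(x)+u(x)$ for at most $2^{33}$ polynomials $u(x)\in\cU$.
\end{lemma}

\begin{proof}
Beukers and Schlickewei \cite{BS96} proved that $X+Y=1$ has at most $2^{8r+8}$ solutions in a finitely generated subgroup of $(\mathbb C^*)^2$ of rank $r$. Fix $\eta$, put $\gamma=-\eta G(\alpha)$, and consider the pairs $i<j$ with $\alpha^i+\alpha^j=\gamma$. Since $\alpha$ is neither $0$ nor a root of unity, there are none if $\gamma=0$. If $\gamma\ne0$, distinct pairs give distinct solutions $(\alpha^i/\gamma,\alpha^j/\gamma)$ in the group generated by $(\alpha,1)$, $(1,\alpha)$ and $(\gamma,\gamma)$. Thus there are at most $2^{32}$ pairs for each $\eta$.
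\end{proof}

Next, nearly all elements of $\cR$ have small height. The proof is an auxiliary polynomial argument of Thue's type; compare the bounded height theorem of \cite{AMZ17}.

\begin{lemma}\label{lem:height}
All but at most $n$ elements $\alpha\in\cR$ satisfy $h(\alpha)\le9\ell/n$.
\end{lemma}

\begin{proof}
Siegel's lemma \cite[Lemma~2.9.1]{BG06} states that $s$ homogeneous linear equations in $N>s$ unknowns, with integer coefficients of absolute value at most $H\ge1$, have a non-zero integer solution with entries of absolute value at most $(NH)^{s/(N-s)}$. Take $s=\lfloor n/2\rfloor$ and $N=n+1$. We obtain a non-zero $Q(x)\in\Zx$, with $\deg Q\le n$ and $L(Q)\le(n+1)^2L(G)$, such that the coefficients of $x^n,\dots,x^{n+s-1}$ in $G(x)Q(x)$ vanish. Write
\[
G(x)Q(x)=R(x)+x^{n+s}P(x),\qquad\deg R<n,\quad\deg P\le n.
\]
Since $\deg(GQ)\ge n$, the polynomial $P(x)$ is not zero. Both $L(P)$ and $2L(Q)+L(R)$ are at most $B:=3(n+1)^2L(G)^2$.

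Let $\alpha\in\cR$ with $P(\alpha)\ne0$, and choose $u(x)\in\cU$ with $G(\alpha)=-u(\alpha)$. Put $B_v=B$ for archimedean $v$, and $B_v=1$ otherwise. If $|\alpha|_v\le1$, then $|P(\alpha)|_v\le B_v$. If $|\alpha|_v>1$, then
\[
|P(\alpha)|_v=|\alpha|_v^{-n-s}\,\big|u(\alpha)Q(\alpha)+R(\alpha)\big|_v\le B_v|\alpha|_v^{k-s}.
\]
The product formula for $P(\alpha)$ now gives $(s-k)h(\alpha)\le\ln B$. For large $n$, we have $s-k\ge n/3$ and $\ln B\le3\ell$. The lemma follows, since $P(x)$ has at most $n$ roots.
\end{proof}

The proof of Theorem~\ref{thm:lower} shows that cyclotomic factors can be a real obstruction. The next lemma removes the obstruction under a single condition.

\begin{lemma}\label{lem:cyc}
If $G(-1)\ne0$, then there are $\gg n^{4/3}$ polynomials $u(x)\in\cU$ for which $G(x)+u(x)$ has no cyclotomic factor.
\end{lemma}

\begin{proof}
Let $E$ be the non-empty set of $\eta\in\{1,-1\}$ with $G(1)+2\eta\ne0$. Let $\cT$ be the set of triples $(\eta,i,d)$ with $\eta\in E$, $1\le i\le k/2$, and $d$ a prime in $(k/4,k/2]$. To such a triple we attach
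\[
g(x)=G(x)+\eta(x^i+x^{i+d}).
\]
Distinct triples give distinct elements of $\cU$, and $|\cT|\asymp k^2/\ln k\asymp n^{4/3}$.

Let $\cE_m$ be the set of triples for which $\Phi_m(x)$ divides $g(x)$. The set $\cE_1$ is empty by the choice of $E$. The set $\cE_2$ is empty since $d$ is odd and $G(-1)\ne0$. Also, $\cE_m$ is empty unless $\varphi(m)\le n$, which forces $m\ll n\ln n$.

Let $m\ge3$, and let $\zeta$ be a primitive $m$th root of unity. Suppose first that $G(\zeta)=0$. A triple in $\cE_m$ then has $\zeta^d=-1$, so $m=2d$ and $\Phi_{2d}(x)$ divides $G(x)$. As $\Phi_{2d}(x)$ has degree $d-1\gg k$, this happens for $O(n/k)$ of the primes $d$. Thus all such $m$ together account for $O(n)$ triples.

Suppose now that $G(\zeta)\ne0$. An unordered pair of complex numbers of modulus $1$ is determined by its sum, provided the sum is not zero. Hence
\begin{equation}\label{eq:pair}
\text{the pair }\{\eta\zeta^i,\eta\zeta^{i+d}\}\text{ is the same for all triples in }\cE_m.
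\end{equation}
For a given $\eta$, this leaves at most two possibilities for $(i,d)$ modulo $m$. If one of them is $(i,d)$, the other is $(i+d,-d)$. We count these triples in three ranges of $m$, using an absolute constant $M\ge4$ that is chosen in the second range.

\smallskip
Case (i): $m>\sqrt k$. Here $|\cE_m|\ll k^2/m^2+1$. These $m$ contribute $O(k^{3/2}+n\ln n)=o(|\cT|)$ triples.

\smallskip
Case (ii): $M<m\le\sqrt k$. By the Brun--Titchmarsh inequality, a residue class modulo $m$ contains $O\big(k/(\varphi(m)\ln k)\big)$ of the primes $d$. Thus $|\cE_m|\ll|\cT|/(m\varphi(m))$. Since $\sum1/(m\varphi(m))$ converges, we can fix $M$ so that these $m$ contribute at most $|\cT|/30$ triples.

\smallskip
Case (iii): $3\le m\le M$. Put $W=M!$. Membership in $\cE_m$ depends only on the image of the triple in
\[
E\times(\Z/W\Z)\times(\Z/W\Z)^*.
\]
By the prime number theorem for arithmetic progressions, these images become equidistributed as $n\to\infty$. With an error of $o(1)$, we may therefore treat the $\cE_m$ as events in this finite set with the uniform probability. By \eqref{eq:pair},
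\begin{equation}\label{eq:prob}
\Pr(\cE_m)\le\frac{2}{m\varphi(m)}.
\end{equation}

Let $r$ run over the odd integers $\ge3$, and put $\sigma=\sum_r1/(r\varphi(r))$. Taking a product over the odd primes $q$, we have
\[
1+\sigma=\prod_q\Big(1+\frac{q}{(q-1)^2(q+1)}\Big)
\le\frac{19}{16}\cdot\frac{101}{96}\cdot\frac{295}{288}\,\exp\Big(\sum_{s\ge5}\frac1{4s^2}\Big)
<1.28\,e^{1/18}<1.36.
\]
We claim that
\begin{equation}\label{eq:odd}
\sum_{r\le M}\Pr(\cE_r)\le\sigma.
\end{equation}
For $m=r$, the pair in \eqref{eq:pair} determines $\eta=(\eta\zeta^i)^r$. If $|E|=2$, this saves a factor of $2$ in \eqref{eq:prob} and gives \eqref{eq:odd}. If $E=\{\eta\}$, then $G(1)=2\eta$ and $g(1)=4\eta$. Since $\Phi_r(1)=q$ when $r$ is a power of the odd prime $q$, the event $\cE_r$ is then empty for prime powers $r$. Every other $r$ is an ordered product of two coprime odd integers $\ge3$ in at least two ways. So \eqref{eq:prob} bounds the sum in \eqref{eq:odd} by $\sigma^2\le\sigma$, and the claim holds.

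By \eqref{eq:prob}, the events $\cE_{2r}$ also have total probability at most $\sigma$. Hence, with probability at least $1-2\sigma$, none of the events $\cE_r$ and $\cE_{2r}$ occurs. Whether this happens is decided by $\eta$, the parity of $i$, and the residues of $i$ and $d$ modulo the odd part of $W$.

Condition on these data, and let $m=2^b$ with $b\ge2$. The first coordinates of $(i,d)$ and $(i+d,-d)$ have opposite parities. So $\cE_m$ contains at most one of the $4^{b-1}$ equally likely classes of $(i,d)$ modulo $m$. The conditional probability that some $\cE_{2^b}$ occurs is thus at most $\sum_{b\ge2}4^{1-b}=1/3$.

Finally, by \eqref{eq:prob}, the events $\cE_{2^br}$ with $b\ge2$ have total probability at most $\sigma/3$. The probability that no $\cE_m$ with $m\le M$ occurs is therefore at least
\[
\frac23(1-2\sigma)-\frac\sigma3=\frac{2-5\sigma}{3}>\frac1{15}.
\]

Combining the estimates, at least $\big(1/15-1/30-o(1)\big)|\cT|$ triples lie in no $\cE_m$.
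\end{proof}

\section{A proof of Theorem~\ref{thm:main}}

We keep the notation of the previous section. The main step is the following count.

\begin{lemma}\label{lem:det}
Let $p$ be a prime dividing the leading coefficient of $G(x)$, and suppose $L(G)\le2p^\lambda$. Then $\cR$ contains $O(n\lambda)$ elements that are $p$-integral.
\end{lemma}

\begin{proof}
Set
\[
t=\lceil40\lambda\rceil,\qquad D=48t,\qquad N=nD,\qquad T=n+49kt.
\]
Suppose that $\cR$ has at least $N+n$ elements that are $p$-integral. We will reach a contradiction. For large $n$, we have $\ell\le\ln(2n)+\lambda\ln p\le2\lambda\ln p$. By Lemma~\ref{lem:height}, there are distinct $p$-integral $\alpha_1,\dots,\alpha_N\in\cR$ with
\begin{equation}\label{eq:h}
h(\alpha_\nu)\le\frac{18\lambda\ln p}{n}\qquad\text{for }1\le\nu\le N.
\end{equation}
For each $\nu$, choose $1\le i_\nu<j_\nu\le k$ with $G(\alpha_\nu)=\pm(\alpha_\nu^{i_\nu}+\alpha_\nu^{j_\nu})$, and put
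\[
y_\nu=G(\alpha_\nu),\qquad z_\nu=\alpha_\nu^{i_\nu}-\alpha_\nu^{j_\nu}.
\]
Since $\alpha_\nu$ is neither $0$ nor a root of unity, we have $z_\nu\ne0$. In the field $\K=\Q(\alpha_1,\dots,\alpha_N)$, consider
\[
\Delta=\det\big(\alpha_\nu^{\,r}\,y_\nu^{\,b}\,z_\nu^{\,t}\big),
\]
where the rows are indexed by $\nu$ and the columns by the pairs $(r,b)$ with $0\le r<n$ and $0\le b<D$. The factors $z_\nu^t$ are included so that the argument covers $p=2$.

Let $c$ be the leading coefficient of $G(x)$. The polynomial $x^rG(x)^b$ has degree $r+nb$ and leading coefficient $c^b$, and these degrees run through $0,1,\dots,N-1$. Column operations therefore reduce $\Delta$ to a Vandermonde determinant:
\begin{equation}\label{eq:vand}
\Delta=\pm\,c^{N(D-1)/2}\prod_{\nu}z_\nu^t\prod_{\nu<\nu'}(\alpha_{\nu'}-\alpha_\nu).
\end{equation}
In particular, $\Delta\ne0$. We estimate $\Delta$ at each place $v$ of $\K$, writing $\mu_\nu=\max\{1,|\alpha_\nu|_v\}$.

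If $v$ lies above $p$, then $|c|_v\le1/p$ and $|\alpha_\nu|_v\le1$ for every $\nu$. By \eqref{eq:vand},
\begin{equation}\label{eq:p}
|\Delta|_v\le p^{-N(D-1)/2}.
\end{equation}

If $v$ is any other finite place, then $|y_\nu|_v$ and $|z_\nu|_v$ are at most $\mu_\nu^k$. Each entry in row $\nu$ then has absolute value at most $\mu_\nu^T$, and
\begin{equation}\label{eq:fin}
|\Delta|_v\le\prod_\nu\mu_\nu^T.
\end{equation}

If $v$ is archimedean, the parallelogram law gives $|y_\nu|_v^2+|z_\nu|_v^2\le4\mu_\nu^{2k}$. By the binomial theorem,
\[
\binom{b+t}{t}|y_\nu|_v^{2b}\,|z_\nu|_v^{2t}\le\big(4\mu_\nu^{2k}\big)^{b+t}.
\]
So the entry in row $\nu$ and column $(r,b)$ has absolute value at most $\mu_\nu^T\kappa_b$, where
\[
\kappa_b=2^{b+t}\binom{b+t}{t}^{-1/2}.
\]
From $\binom{b+t}{t}\ge\big((b+1)/t\big)^t$ and $D!\ge(D/3)^D$, we get
\[
\prod_{b=0}^{D-1}\binom{b+t}{t}\ge\Big(\frac{D}{3t}\Big)^{Dt}=16^{Dt},
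\qquad\text{so that}\qquad
\prod_{b=0}^{D-1}\kappa_b\le2^{D(D-1)/2-Dt}.
\]
Each value of $b$ occurs in $n$ columns. Expanding the determinant into its $N!\le N^N$ terms gives
\begin{equation}\label{eq:inf}
|\Delta|_v\le N^N\,2^{N(D-1)/2-Nt}\prod_\nu\mu_\nu^T.
\end{equation}

We insert \eqref{eq:p}, \eqref{eq:fin} and \eqref{eq:inf} into the product formula for $\Delta$ and divide by $N$. This yields
\[
\frac{D-1}{2}\ln\frac p2+t\ln2\le\ln N+\frac TN\sum_{\nu=1}^Nh(\alpha_\nu).
\]
Since $(D-1)/2\ge t$, the left side is at least $t\ln p$. Using \eqref{eq:h} and dividing by $t\ln p$, we find
\[
1\le\frac{\ln N}{t\ln2}+\frac{18\lambda}{t}+\frac{882\,k\lambda}{n}.
\]
The middle term is at most $9/20$. The first term tends to $0$ as $n\to\infty$. So does the last, because $k\lambda/n\le(\ln n)^{-1/2}$. This is a contradiction for large $n$.
\end{proof}

\begin{lemma}\label{lem:key}
Let $F(x)\in\Zx$ have degree at most $n$, with $F(0)F(-1)\ne0$. Let $p$ be a prime that divides $F(0)$ exactly once, or divides the coefficient of $x^n$ exactly once. If $L(F)\le2p^\lambda$, then $F(x)+\eta(x^i+x^j)$ is irreducible for some $\eta=\pm1$ and some $0<i<j<n$.
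\end{lemma}

\begin{proof}
If $p$ divides the coefficient of $x^n$ exactly once, take $G(x)=F(x)$. Otherwise, take $G(x)=x^nF(1/x)$. In both cases, $G(x)$ has degree $n$, its leading coefficient $c$ is divisible by $p$ exactly once, $G(-1)\ne0$, and $L(G)\le2p^\lambda$.

By Lemma~\ref{lem:cyc}, there are $\gg n^{4/3}$ polynomials $u(x)\in\cU$ for which $G(x)+u(x)$ has no cyclotomic factor. By Lemmas~\ref{lem:mult} and~\ref{lem:det}, there are only $O(n\lambda)=O(n^{4/3}/\ln n)$ for which $G(x)+u(x)$ has a $p$-integral root in $\cR$. There is at most one for which $G(x)+u(x)=cx^n$. We can therefore choose $u(x)\in\cU$ so that
\[
G(x)+u(x)=x^sA(x),
\]
where $s\ge0$, the polynomial $A(x)\in\Zx$ is non-constant, $A(0)\ne0$, and no root of $A(x)$ is $p$-integral.

If $A(x)$ were reducible, then by Gauss's lemma it would be a product of two non-constant polynomials in $\Zx$. As $p^2\nmid c$, one of them would have leading coefficient prime to $p$, and its roots would be $p$-integral. Hence $A(x)$ is irreducible.

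In the first case, $G(0)+u(0)=F(0)\ne0$. Thus $s=0$, and $F(x)+u(x)=A(x)$ is irreducible. In the second case,
\[
F(x)+x^nu(1/x)=x^{n-s}A(1/x).
\]
This is the reciprocal polynomial of $A(x)$, which is irreducible because $A(x)$ is irreducible and $A(0)\ne0$. Since $k<n$, both $u(x)$ and $x^nu(1/x)$ have the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In each part, we find a polynomial $F(x)$ near $f(x)$, with the same coefficient of $x^n$, to which Lemma~\ref{lem:key} applies. The lemma then gives $\delta_n(f)\le L(f-F)+2$ without changing that coefficient. We will always have $L(f-F)\le2$, so the condition $L(F)\le2p^\lambda$ follows from $L(f)\le p^\lambda$.

For (i), take $p=2$. If $4\mid a_0$, consider the two polynomials $f(x)+2$ and $f(x)-2$. Otherwise, choose $b\in\{-1,0,1\}$ with $a_0+b\equiv2\pmod4$, and consider $f(x)+b$ and $f(x)+b+x$. In either case, both polynomials have constant term congruent to $2$ modulo $4$, and they take different values at $-1$. Let $F(x)$ be one that does not vanish at $-1$. Then $L(f-F)\le2$, so $\delta_n(f)\le4$.

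For (ii), suppose first that $a_0\ne0$. Let $F(x)$ be one of $f(x)$ and $f(x)+x$ that does not vanish at $-1$. If instead $a_0=0$, then $p$ divides $a_n$ exactly once, and we let $F(x)$ be one of $f(x)+1$ and $f(x)-1$ that does not vanish at $-1$. In both cases $L(f-F)\le1$, so $\delta_n(f)\le3$.

For (iii), we have $f(0)\ne0$, and at least one of $f(1)$ and $f(-1)$ is non-zero. The substitution $x\mapsto-x$ preserves the hypotheses and the conclusion, so we may assume $f(-1)\ne0$. Taking $F(x)=f(x)$ gives $\delta_n(f)\le2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMZ17} F.~Amoroso, D.~Masser and U.~Zannier, \emph{Bounded height in pencils of finitely generated subgroups}, Duke Math. J. \textbf{166} (2017), 2599--2642.

\bibitem{A70} T.~M. Apostol, \emph{Resultants of cyclotomic polynomials}, Proc. Amer. Math. Soc. \textbf{24} (1970), 457--462.

\bibitem{BF10} P.~Banerjee and M.~Filaseta, \emph{On a polynomial conjecture of P\'al Tur\'an}, Acta Arith. \textbf{143} (2010), 239--255.

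\bibitem{BK24} P.~Banerjee and A.~Kundu, \emph{The Brun--Hooley sieve for $\mathbb F_2[X]$ and squarefree shifts of integer polynomials}, Proc. Edinb. Math. Soc., published online 2024.

\bibitem{BS96} F.~Beukers and H.~P. Schlickewei, \emph{The equation $x+y=1$ in finitely generated groups}, Acta Arith. \textbf{78} (1996), 189--199.

\bibitem{BG06} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{BP89} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{BV19} E.~Breuillard and P.~P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. \textbf{223} (2019), 195--249.

\bibitem{CS82} D.~C. Cantor and E.~G. Straus, \emph{On a conjecture of D.~H. Lehmer}, Acta Arith. \textbf{42} (1982), 97--100.

\bibitem{C71} R.~Crocker, \emph{On the sum of a prime and of two powers of two}, Pacific J. Math. \textbf{36} (1971), 103--107.

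\bibitem{DS18} A.~Dubickas and M.~Sha, \emph{The distance to square-free polynomials}, Acta Arith. \textbf{186} (2018), 243--256.

\bibitem{F14} M.~Filaseta, \emph{Is every polynomial with integer coefficients near an irreducible polynomial?}, Elem. Math. \textbf{69} (2014), 130--143.

\bibitem{FM12} M.~Filaseta and M.~J. Mossinghoff, \emph{The distance to an irreducible polynomial, II}, Math. Comp. \textbf{81} (2012), 1571--1585.

\bibitem{FM20} M.~Filaseta and R.~A. Moy, \emph{The distance to a squarefree polynomial over $\mathbb F_2[x]$}, Acta Arith. \textbf{193} (2020), 419--427.

\bibitem{S67} A.~Schinzel, \emph{Reducibility of polynomials and covering systems of congruences}, Acta Arith. \textbf{13} (1967), 91--101.

\bibitem{S70} A.~Schinzel, \emph{Reducibility of lacunary polynomials, II}, Acta Arith. \textbf{16} (1970), 371--392.

\end{thebibliography}

\end{document}
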